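\documentclass[a4paper]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{mathtools}
\usepackage[colorlinks=true, linkcolor=blue, urlcolor=blue, citecolor=blue]{hyperref}

\let\phi\varphi
\let\epsilon\varepsilon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}^2}
\newcommand{\fcg}{\mathcal{C}^\dagger}
\newcommand{\WW}{\mathcal{W}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}

\title{Pseudo-rotations of the torus are distorted}
\author{Claude}
\date{Autonomous unpublished manuscript}

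\begin{document}

\maketitle

\begin{abstract}
Using the hyperbolicity of the fine curve graph, we prove that a homeomorphism of the torus is distorted in the identity component of the homeomorphism group if and only if its rotation set is a single point.
This settles the torus case of a conjecture of Militon.
We also show that a homeomorphism whose rotation set is a segment of irrational slope is distorted in the full homeomorphism group, although it is undistorted in the identity component.
\end{abstract}

\section{Introduction}
This article determines the distortion elements among the homeomorphisms of the torus that are isotopic to the identity.
An element $f$ of a group is \emph{distorted} if it lies in a finitely generated subgroup in which the word length of $f^n$ grows sublinearly.
The notion entered surface dynamics through the work of Polterovich \cite{Polterovich} and of Franks and Handel \cite{FH} on actions of lattices.
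Calegari and Freedman \cite{CF} then showed that every element of $\Homeo_0(S^2)$ is distorted.

On a surface $S$ with infinite fundamental group there is an obstruction.
Let $d_n$ be the diameter of the image of a fundamental domain under a lift of $f^n$ to the universal covering.
If $f$ is distorted in $\Homeo_0(S)$, then $d_n/n\to 0$, and maps with this property are called \emph{non-spreading}.
Militon \cite{Militon14} conjectured that, conversely, every non-spreading map is distorted.
He proved this under the stronger assumption $d_n\log(d_n)/n\to 0$, and gave examples in which $d_n/n$ decays arbitrarily slowly.
In \cite{Militon18}, he proved the conjecture for orientable surfaces with non-empty boundary.
To our knowledge, it has remained open for every closed orientable surface of positive genus.

On the torus, the non-spreading maps are the \emph{pseudo-rotations}, i.e.\ the maps whose rotation set is a single point.
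Our main result is the conjecture in this case:

\begin{theorem}\label{thm:intro}
An element of $\Homeo_0(\TT)$ is distorted in $\Homeo_0(\TT)$ if and only if it is a pseudo-rotation.
\end{theorem}

No regularity, invariant measure or condition on the rotation vector is assumed.
The proof also shows that the answer changes when all mapping classes are allowed:

\begin{theorem}\label{thm:full-group}
If the rotation set of $f\in\Homeo_0(\TT)$ is a non-degenerate segment of irrational slope, then $f$ is distorted in $\Homeo(\TT)$, but not in $\Homeo_0(\TT)$.
\end{theorem}

The logarithm in Militon's criterion has a simple origin.
The map $f^n$ is a product of about $d_n$ small homeomorphisms.
By a construction of Avila \cite{Avila}, a finitely generated group can store any sequence of small homeomorphisms, but it takes about $\log i$ letters to retrieve the $i$-th one.
We remove this loss by showing that a conjugate of $f^n$ is a word of length $O(d_n)$ in a \emph{bounded} number of small homeomorphisms (Theorem~\ref{thm:short-words}).

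Our main tool is the fine curve graph of Bowden, Hensel and Webb \cite{BHW1}.
In \cite{BHW2}, and in B\"oke's work on the projective plane \cite{Boeke}, its hyperbolicity is combined with bicorn surgery and a notion of size for curves to produce quasi-morphisms, and thereby lower bounds for lengths in the group.
We use the same three ingredients to obtain upper bounds.
Hyperbolicity yields a curve that $f^n$ moves a bounded distance, and bicorn surgery keeps its size comparable to $d_n$.
It follows that a conjugate of $f^n$ is a bounded product of maps supported in annuli, and in an annulus the loss can be avoided by a direct construction.

We do not settle the conjecture in genus at least two, see Remark~\ref{rem:higher-genus}.
Nor do we decide whether every pseudo-rotation has conjugates arbitrarily close to a translation, a question related to \cite{Kwapisz}, \cite{BCLP} and \cite{Militon18}.

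\paragraph{Organisation of the paper.}
Section~\ref{sec:background} fixes notation and recalls the results that we cite.
In section~\ref{sec:small}, we show that nearby curves of controlled size are joined by short paths of curves of controlled size.
In section~\ref{sec:distortion}, we turn such paths into words and prove the two theorems.

\section{Background}\label{sec:background}
Throughout, $C$ denotes an absolute constant whose value may change from one occurrence to the next.

\subsection{Groups of homeomorphisms}
\paragraph{Definitions.}
Let $\TT=\RR^2/\ZZ^2$ carry the flat metric, and set $G\coloneqq\Homeo_0(\TT)$.
This is the group of homeomorphisms $g$ whose lifts $\tilde g$ to $\RR^2$ commute with integer translations.
The \emph{spread} of $g\in G$ is
\[ \|g\|\coloneqq\diam\{\tilde g(z)-z\mid z\in\RR^2\}. \]
It does not depend on the lift, and satisfies $\|g^{-1}\|=\|g\|$ and $\|gh\|\le\|g\|+\|h\|$.
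The diameter of $\tilde g([0,1]^2)$ differs from $\|g\|$ by at most $\sqrt2$.

\paragraph{Rotation sets.}
By \cite{MZ}, the sets $\frac1n\{\tilde f^n(z)-z\mid z\in\RR^2\}$ converge in the Hausdorff metric to a compact convex set $\rho(\tilde f)$, the \emph{rotation set}.
Hence
\[ \sigma(f)\coloneqq\lim_{n\to\infty}\frac{\|f^n\|}{n}=\diam\rho(\tilde f), \]
and $f$ is a pseudo-rotation exactly when $\sigma(f)=0$.
For $A\in\SL_2(\ZZ)$, we have $\rho(A\tilde fA^{-1})=A\rho(\tilde f)$.

\paragraph{Small homeomorphisms.}
For $0<\eta<1$, let $V\subset G$ be the set of elements with a lift that moves no point further than $\eta$.
This set is symmetric and generates $G$.
By the local fragmentation theorem of Edwards and Kirby \cite{EK} (see also \cite{Mann}), we can fix $\eta$ and closed discs $B_1,\dots,B_m\subset\TT$ so that every element of $V$ is a product $h_1\cdots h_m$ with $h_i$ supported in $B_i$.

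\begin{definition}
We write $\WW(r,k)$ for the set of elements of $G$ that are words of length at most $k$ in at most $r$ elements of $V$ and their inverses.
\end{definition}

Note that $\WW(r,k)\,\WW(r',k')\subseteq\WW(r+r',k+k')$, and that all translations lie in $\WW(1,C)$.

\subsection{Distortion}
In a group with a finite generating set and word length $|\cdot|$, the \emph{stable length} of $f$ is $\lim_n|f^n|/n$.
It is invariant under conjugation and is multiplied by $n$ when $f$ is replaced by $f^n$.
Thus $f$ is distorted if its stable length vanishes in some finitely generated subgroup.
We include elements of finite order in this definition.

\begin{lemma}[cf.\ \cite{CF}]\label{lem:storage}
For every sequence $h_1,h_2,\dots$ in $V$, there is a finitely generated subgroup of $G$ that contains all $h_i$ and in which $|h_i|\le Ci$.
\end{lemma}

\begin{proof}
By fragmentation, it suffices to treat a sequence supported in one closed disc $B$.
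Choose larger discs $B\subset B'\subset B''$.
Let $S$ be supported in $B'$, with the discs $S^j(B)$, $j\ge0$, pairwise disjoint and converging to a point.
Let $R$ be supported in $B''$, with the same property for the discs $R^i(B')$.
The infinite products
\[ K_i=\prod_{j\ge0}S^jh_iS^{-j},\qquad H=\prod_{i\ge1}R^iK_iR^{-i} \]
are homeomorphisms supported in discs, so they belong to $G$.
The map $R^{-i}HR^i$ agrees with $K_i$ on $B'$, and therefore $[R^{-i}HR^i,S]=[K_i,S]=h_i$.
\end{proof}

\subsection{The fine curve graph}
\paragraph{Definitions.}
A \emph{curve} is an essential simple closed curve in $\TT$.
The \emph{fine curve graph} $\fcg$ has the curves as vertices.
Two curves are adjacent if they are disjoint, or if they meet in a single point and cross there.
We write $d^\dagger$ for the graph distance.
The group $\Homeo(\TT)$ acts on $\fcg$ by isometries.

Let $\alpha$ be a curve with homology class $\pm v\in\ZZ^2$.
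A \emph{lift} of $\alpha$ is a component of its preimage in $\RR^2$, and a \emph{period} is a subarc of a lift that joins a point $z$ to $z+v$.
As in \cite{BHW2} and \cite{Boeke}, the \emph{size} of $\alpha$ is the largest diameter of a period.
We have
\[ \size(\alpha)\ge|v|\ge1,\qquad \size(g\alpha)\le\size(\alpha)+\|g\|\quad\text{for }g\in G. \]
A curve is \emph{linear} if its lifts are straight lines.

\paragraph{Polygonal curves.}
Every curve $\gamma$ is disjoint from polygonal curves that are arbitrarily close to it.
These can be chosen with size at most $\size(\gamma)+1$, and transverse to finitely many given polygonal curves.
We call a path in $\fcg$ \emph{generic} if it consists of pairwise transverse polygonal curves.
Two transverse polygonal curves at distance $r$ are joined by a generic path of length at most $3r+2$.
Indeed, each edge of a geodesic can be approximated by a polygonal edge, and two curves that are very close to the same curve are disjoint from a common polygonal curve.

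\paragraph{Bicorns.}
A \emph{bicorn} of two transverse curves $\alpha,\beta$ is a curve that is the union of a subarc of $\alpha$ and a subarc of $\beta$.
We also count $\alpha$ and $\beta$ as bicorns.
Every period of a bicorn $\gamma$ consists of at most three arcs, each contained in a period of $\alpha$ or $\beta$, so
\begin{equation}\label{eq:bicorn-size}
\size(\gamma)\le2\big(\size(\alpha)+\size(\beta)\big).
\end{equation}

\subsection{Hyperbolicity}
We write $(x\cdot y)_w=\frac12\big(d(w,x)+d(w,y)-d(x,y)\big)$.
A metric space is \emph{$\delta$-hyperbolic} if $(x\cdot z)_w\ge\min\{(x\cdot y)_w,(y\cdot z)_w\}-\delta$ for all points $w,x,y,z$.

\begin{theorem}[\cite{Rasmussen}, \cite{BHW1}, \cite{BHW2}]\label{thm:hyperbolic}
The graph $\fcg$ is hyperbolic.
Moreover, if $\alpha$ and $\beta$ are transverse polygonal curves, then every point on a geodesic from $\alpha$ to $\beta$ is within distance $C$ of a bicorn of $\alpha$ and $\beta$.
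\end{theorem}

Rasmussen proves the corresponding statement, with uniform constants, for the non-separating curve graphs of all punctured tori.
It passes to $\fcg$ by puncturing the bigons, see \cite[section 3]{BHW1} and \cite[Theorem 2.2 and Lemma 4.2]{BHW2}.
Working with smooth, polygonal or topological curves gives quasi-isometric graphs.

The \emph{translation length} of an isometry $g$ is $\lim_n d(x,g^nx)/n$.
We need the following standard consequence of hyperbolicity.

\begin{lemma}\label{lem:midpoint}
Let $g$ be an isometry of a $\delta$-hyperbolic space with translation length zero.
Let $L=d(x,gx)$, and suppose that $d(x,p)$ and $d(p,gx)$ are both at most $L/2+K$.
Then $d(p,gp)\le4K+6\delta$.
\end{lemma}

\begin{proof}
If $d(x,g^2x)>L+2\delta$, then $g$ has positive translation length \cite[Chapter 9, Lemme 2.2]{CDP}.
Hence $(gx\cdot g^{-1}x)_x\ge L/2-\delta$.
Put $p'=g^{-1}p$.
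The assumption implies that $(p\cdot gx)_x$ and $(p'\cdot g^{-1}x)_x$ are at least $L/2-K$.
Using hyperbolicity twice, we get $(p\cdot p')_x\ge L/2-K-3\delta$.
As $p$ and $p'$ are within distance $L/2+K$ of $x$, the claim follows.
\end{proof}

\section{Curves of controlled size}\label{sec:small}
The distance in $\fcg$ does not see the size of curves, so a short path between two small curves may pass through very large ones.
In this section we show that this can be avoided.
We then straighten adjacent curves by homeomorphisms of controlled spread.

\subsection{Parallel curves}
Fix a polygonal curve $\alpha$ with class $v$.
Denote its lifts by $\alpha_i$, $i\in\ZZ$, ordered from bottom to top, and let $\tau$ be the translation by $v$.
The first lemma adds size control to the surgery behind the crossing number estimates of \cite{BHMMW}.

\begin{lemma}\label{lem:surgery}
Let $\gamma$ be a polygonal curve transverse to $\alpha$, and suppose that a lift of $\gamma$ meets exactly $k<\infty$ of the lines $\alpha_i$.
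Then there is a path of length at most $k+1$ from $\gamma$ to $\alpha$ whose inner vertices have size at most $\size(\gamma)+3k\size(\alpha)$.
\end{lemma}

\begin{proof}
The curve $\gamma$ is isotopic to $\alpha$, and for $k=0$ it is adjacent to $\alpha$.
Let $k\ge1$, fix a lift $\tilde\gamma$, and let $\alpha_t$ be the highest line that it meets.
Let $L$ be the open region below $\tilde\gamma$.
We call the components of $\alpha_t\cap L$ \emph{chords}.
Each chord lies in a period of $\alpha$ and cuts off a bounded disc from $L$, and there are finitely many chords modulo $\tau$.

Let $L'$ be the unbounded component of $L\setminus\alpha_t$.
It lies below $\alpha_t$.
Its boundary is a $\tau$-invariant line, obtained from $\tilde\gamma$ by replacing disjoint subarcs with chords that have the same endpoints.
Therefore each period of $\partial L'$ lies in the $\size(\alpha)$-neighbourhood of a period of $\tilde\gamma$.

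The lift of $\gamma$ directly below $\tilde\gamma$ does not reach $\alpha_t$, so it lies in $L'$.
Pushing $\partial L'$ slightly into $L'$, equivariantly under $\tau$, we thus get a line between two consecutive lifts of $\gamma$.
It projects to a polygonal curve $\gamma'$ that is disjoint from $\gamma$ and transverse to $\alpha$, with $\size(\gamma')\le\size(\gamma)+3\size(\alpha)$.
This lift of $\gamma'$ misses $\alpha_t$, and it only meets lines that $\tilde\gamma$ meets.
The lemma follows by induction on $k$.
\end{proof}

\begin{corollary}\label{cor:translation-length}
The translation length of $f\in G$ on $\fcg$ is at most $\sigma(f)$.
\end{corollary}

\begin{proof}
Let $\lambda$ be a horizontal linear curve.
A lift of $f^n\lambda$ lies in a horizontal band of height $\|f^n\|$.
Applying Lemma~\ref{lem:surgery} to $\lambda$ and a polygonal curve close to $f^n\lambda$, we get $d^\dagger(\lambda,f^n\lambda)\le\|f^n\|+C$.
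\end{proof}

\subsection{Short paths}
The argument in this subsection is in the spirit of the bounded geodesic image theorem of Masur and Minsky \cite{MM}.

For $k\ge1$, a \emph{$k$-strip} is the closed region $\Sigma$ between $\alpha_i$ and $\alpha_{i+k}$.
The map from the annulus $\Sigma/\tau$ to $\TT$ is at most $(k+1)$-to-one.
Let $\gamma$ be a polygonal curve transverse to $\alpha$.
A \emph{$k$-crossing} of $\gamma$ is a subarc of a lift of $\gamma$ that joins the two boundary lines of a $k$-strip and otherwise lies in its interior.
We record three observations.
\begin{enumerate}
\item[(a)] If $\gamma$ has a $k$-crossing, then it has an integer translate of that crossing in every $k$-strip.
\item[(b)] Distinct $k$-crossings of $\gamma$ in the same $k$-strip $\Sigma$ are disjoint, so each of them embeds in $\Sigma/\tau$.
In particular, a $k$-crossing passes at most $k+1$ times over each point of $\gamma$, and its diameter is at most $(k+1)\size(\gamma)$.
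\item[(c)] If $\gamma$ has no $k$-crossing, then each lift of $\gamma$ meets at most $k$ lines $\alpha_i$.
Hence $\gamma$ is isotopic to $\alpha$, and each lift lies in a $(k+1)$-strip.
\end{enumerate}

\begin{lemma}\label{lem:barrier}
Let $\gamma,\gamma'$ be adjacent polygonal curves transverse to $\alpha$.
Suppose that $\gamma'$ has a $k$-crossing of diameter at most $E$, where $k\ge2$ and $E\ge\size(\alpha)$.
Then:
\begin{enumerate}
\item every $(k-1)$-crossing of $\gamma$ has diameter at most $4(k+3)E$;
\item if $\gamma$ has no $(k-1)$-crossing, then $\size(\gamma)\le4(k+3)E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be a $(k-1)$-crossing of $\gamma$ in the first case, and a period of $\gamma$ in the second.
By (b) and (c), the arc $c$ lies in a $k$-strip $\Sigma$, and it embeds in $\Sigma/\tau$ except that its two endpoints may be identified.
By (a), there is a $k$-crossing $b$ of $\gamma'$ in $\Sigma$ with diameter at most $E$.

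The arcs $\tau^jb$ cut $\Sigma$ into discs.
Each disc is bounded by two of these arcs and two periods of $\alpha$, so its diameter is at most $4E$.
The curves $\gamma$ and $\gamma'$ have at most one common point, which has at most $k+1$ preimages in $\Sigma/\tau$.
Hence $c$ meets the arcs $\tau^jb$ in at most $k+2$ points altogether.
These cut $c$ into at most $k+3$ pieces, each contained in one of the discs.
\end{proof}

\begin{proposition}\label{prop:small-paths}
For every $r\ge1$ there is a constant $C_r$ with the following property.
If two curves of size at most $D$ are joined by a generic path of length $r$, then they are joined by a path of length at most $C_r$ whose vertices all have size at most $C_rD$.
\end{proposition}

\begin{proof}
We use induction on $r$, the case $r=1$ being trivial.
Let $\alpha=\gamma_0,\gamma_1,\dots,\gamma_r$ be the given path, and define strips and crossings with respect to $\alpha$.
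In this proof, ``small'' means at most $D$ times a constant depending on $r$.
It suffices to find $j\ge1$ such that $\gamma_j$ has small size and is joined to $\alpha$ by a path of curves of small size, of length at most $r+1$.
Indeed, if $j<r$ we can then apply the induction hypothesis to $\gamma_j,\dots,\gamma_r$.

Let $j$ be the largest index in $\{1,\dots,r\}$ for which $\gamma_j$ has no $j$-crossing, and put $j=0$ if there is none.
For $j<i\le r$, the curve $\gamma_i$ has an $i$-crossing, and we claim that all its $i$-crossings have small diameter.
For $i=r$ this is (b).
For the other indices it follows by downward induction from the first part of Lemma~\ref{lem:barrier}.

Suppose that $j\ge1$.
Then $\gamma_j$ has small size: by assumption if $j=r$, and by the second part of Lemma~\ref{lem:barrier} otherwise.
By (c), its lifts meet at most $j$ lifts of $\alpha$, so Lemma~\ref{lem:surgery} provides the required path.

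Suppose that $j=0$.
Then $\gamma_1$ has a $1$-crossing of small diameter.
As $\gamma_1$ is adjacent to $\alpha$, it meets $\alpha$ exactly once, and this crossing is a full period.
So $\gamma_1$ has small size, and we take the index $1$.
\end{proof}

\subsection{Straightening curves}

\begin{lemma}\label{lem:straighten}
If $\alpha$ and $\beta$ are adjacent curves of size at most $D$, then there is $c\in G$ with $\|c\|\le20D$ such that $c(\alpha)$ and $c(\beta)$ are linear.
\end{lemma}

\begin{proof}
Assume first that the curves cross once.
Their lifts cut the plane into discs, each of which is a fundamental domain bounded by four periods, and so has diameter at most $4D$.
Linear curves in the same two classes cut the plane into parallelograms of diameter at most $2D$.
There is $c\in G$ taking the first pair of curves to the second.
A lift of $c$ maps a disc onto a parallelogram, so $\|c\|\le6D$.

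Now assume that the curves are disjoint, with class $v$, and think of $v$ as horizontal.
Let $\alpha_0,\beta_0,\alpha_1$ be consecutive lifts of $\alpha\cup\beta$.
The line $\alpha_1$ is a translate of $\alpha_0$ by a vector of height $1/|v|\le1$, so all three lie in a horizontal band of height $2D$.
A vertical segment across this band contains an arc $b$ that crosses the strip between $\alpha_0$ and $\beta_0$, and an arc $b'$ that crosses the strip between $\beta_0$ and $\alpha_1$.
The lifts of $\alpha$ and $\beta$ and the integer translates of $b$ and $b'$ cut the plane into discs of diameter at most $6D$.

We define a lift of $c$ cell by cell, commuting with integer translations.
Parametrise $\alpha_0$ and $\beta_0$ so that increasing the parameter by one adds $v$.
Send $\alpha_0(t)$ to $\alpha_0(0)+tv$.
Send $\beta_0(t)$ to $z+tv$, where $z$ lies strictly between the images of $\alpha_0$ and $\alpha_1$, on the vertical line through $\beta_0(0)$.
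So far, no point has been moved further than $4D$.
Send $b$ and $b'$ to the straight segments between the images of their endpoints, and extend over the discs by the Schoenflies theorem.
Each disc is mapped onto a parallelogram whose vertices are the images of its corners.
Hence no point is moved further than $10D$.
\end{proof}

\section{Distortion}\label{sec:distortion}

\subsection{Homeomorphisms of annuli}
Given a primitive vector $v\in\ZZ^2$ of length $\ell$, we use orthonormal coordinates $(x,y)$ in which $v=(\ell,0)$, and we put $w=1/\ell$.
The lifts of a linear curve of class $v$ are then the lines $y\in y_0+w\ZZ$.
A \emph{linear annulus} is the image in $\TT$ of a band $\{y_1\le y\le y_2\}$ with $0<y_2-y_1<w$.

A map $(x,y)\mapsto(x,\psi(y))$, where $\psi$ is an increasing homeomorphism with a fixed point and $\psi(y+w)=\psi(y)+w$, descends to an element of $G$.
We call such elements \emph{vertical}.
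They move points by at most $w\le1$, and linear interpolation between $\psi$ and the identity shows that they lie in $\WW(C,C)$.

The next lemma is a version of Militon's fragmentation estimate \cite{Militon14} that is uniform in the circumference of the annulus.
Producing homeomorphisms from families of disjoint arcs in this way goes back to \cite{BCLP}.

\begin{lemma}\label{lem:interpolation}
Let $\ell\ge1$, $D\ge1$ and $0<\theta\le1$.
Let $\mathcal H$ be the group of homeomorphisms of $\RR\times[0,1]$ that fix the boundary pointwise and commute with the translation $\tau$ by $(\ell,0)$.
If $g\in\mathcal H$ satisfies $|x\circ g-x|\le D$, then there are $g_0=\id,g_1,\dots,g_k=g$ in $\mathcal H$ with $k\le6D/\theta$ and $|x\circ g_i-x\circ g_{i-1}|\le\theta$.
\end{lemma}

\begin{proof}
Let $m=\lceil4\ell/\theta\rceil$ and $d=\ell/m$, so that $\theta/5\le d\le\theta/4$.
Put $k=\lceil D/d\rceil$ and
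\[ u_i=\Big(1-\frac ik\Big)\,x+\frac ik\,(x\circ g),\qquad 0\le i\le k. \]
Then $u_i\circ\tau=u_i+\ell$, we have $u_i=x$ on the boundary, and $|u_i-u_{i-1}|\le d$.

For $n\in\ZZ$, the level set $\{u_i=nd\}$ is compact and separates the two ends of the strip.
It therefore contains a continuum joining the boundary lines, necessarily at the points $(nd,0)$ and $(nd,1)$.
So these two points are joined by a properly embedded arc $c_{i,n}$ in the open set $\{|u_i-nd|<d/2\}$.
We choose these arcs so that $c_{i,n+m}=\tau c_{i,n}$.
For $i=0$ we take the vertical segments $\{nd\}\times[0,1]$, and for $i=k$ their preimages under $g$.

For fixed $i$, the arcs are pairwise disjoint.
By the Schoenflies theorem there is $g_i\in\mathcal H$ that maps $c_{i,n}$ to $\{nd\}\times[0,1]$ for all $n$.
We can take $g_0=\id$ and $g_k=g$.

On $c_{i,n}$ we have $|u_{i-1}-nd|<3d/2$.
Hence this arc misses $c_{i-1,n-2}$ and $c_{i-1,n+2}$, and it lies between them because its endpoints do.
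A point between $c_{i,n}$ and $c_{i,n+1}$ therefore satisfies $x\circ g_i\in[nd,(n+1)d]$ and $x\circ g_{i-1}\in[(n-2)d,(n+3)d]$.
These values differ by at most $3d\le\theta$.
\end{proof}

The lemma writes $g$ as a product of $k$ small maps, which are in general all different.
We now place them in $k$ disjoint layers, where together they form a single small map, and read them off in order by shifting the layers.
This is a variation on the displacement technique of Burago, Ivanov and Polterovich \cite{BIP}.

\begin{proposition}\label{prop:annulus}
Let $D\ge1$.
Suppose that $g\in G$ has a lift that is the identity outside the preimage of a linear annulus and moves no point further than $D$.
Then $g\in\WW(C,CD)$.
\end{proposition}

\begin{proof}
Choose a parallel linear annulus $A$ of width at most $\eta/2$.
In its interior, choose pairwise disjoint linear annuli $A_j$, $j\in\ZZ$, in increasing order, and a vertical map $s$ supported in $A$ with $s(A_j)=A_{j+1}$.
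Let $s_-$ be a vertical map supported in $A$ that agrees with $s^{-1}$ on $A_j$ for $j\le0$ and is the identity on $A_j$ for $j\ge1$.
Both $s$ and $s_-$ lie in $V$.
For $e$ supported in $A_0$, we write $e^{(j)}=s^jes^{-j}$.

If we choose $A$ inside the given annulus, then a vertical map conjugates $g$ to a map supported in $A_0$.
This conjugation keeps the bound on the displacement in the $x$-direction, and it is by an element of $\WW(C,C)$.
So we may assume that $g$ is supported in $A_0$.
Lemma~\ref{lem:interpolation} with $\theta=\eta/2$ gives maps $g_0=\id,\dots,g_k=g$ supported in $A_0$, with $k\le CD$.
Put $g_i=\id$ for $i<0$ and $g_i=g$ for $i>k$, and let $e_i=g_ig_{i-1}^{-1}$.
The maps
\[ t=\prod_{j\in\ZZ}e_j^{(j)},\qquad t'=\prod_{j\le-1}e_{j+k+1}^{(j)} \]
are finite products of maps with disjoint supports.
They change each coordinate by at most $\eta/2$, so they lie in $V$.

On $A_j$ we have $ts=s\,e_{j+1}^{(j)}$, and outside the layers we have $ts=s$.
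Consequently,
\[ \Psi\coloneqq s^{-k}(ts)^k=\prod_{j\in\ZZ}\big(e_{j+k}\cdots e_{j+1}\big)^{(j)}=\Psi_+\prod_{j\le0}g_{j+k}^{(j)}, \]
where $\Psi_+$ is supported in the layers with $j\ge1$.
Conjugation by $s_-$ fixes $\Psi_+$ and lowers the other factors by one layer:
\[ s_-\Psi s_-^{-1}=\Psi_+\prod_{j\le-1}g_{j+k+1}^{(j)}. \]
Comparing the two products layer by layer, we find $s_-\Psi s_-^{-1}\Psi^{-1}=g^{-1}t'$.
Thus $g=t'\,\Psi s_-\Psi^{-1}s_-^{-1}$ is a word of length at most $6k+3$ in $s$, $s_-$, $t$ and $t'$.
\end{proof}

\begin{corollary}\label{cor:linear}
Let $D\ge1$.
If $g\in G$ maps some linear curve to a linear curve and $\|g\|\le D$, then $g\in\WW(C,CD)$.
\end{corollary}

\begin{proof}
After composing with a translation and choosing the origin of our coordinates, we may assume that a lift $\tilde g$ preserves the line $y=0$ and fixes a point on it.
Then $\tilde g$ moves no point further than $D$.
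Write $\tilde g(x,0)=(\phi(x),0)$.
Choose a continuous function $\chi\colon[-w/4,w/4]\to[0,1]$ that vanishes at the endpoints and has $\chi(0)=1$.
The formula
\[ (x,y)\mapsto\big((1-\chi(y))\,x+\chi(y)\,\phi(x),\;y\big) \]
defines an element $a\in G$ to which Proposition~\ref{prop:annulus} applies.

The map $g'=a^{-1}g$ has a lift that fixes the lines $y\in w\ZZ$ pointwise and moves no point further than $2D$.
Conjugate its restriction to $\{0\le y\le w\}$ by the affine vertical contraction onto $\{\epsilon\le y\le w-\epsilon\}$, and extend by the identity.
Proposition~\ref{prop:annulus} applies to the resulting map $g''\in G$.
As $\epsilon\to0$, the maps $g''$ converge uniformly to $g'$, so $g'\in Vg''$ for small $\epsilon$.
\end{proof}

\subsection{Conjugating to short words}
We can now combine the geometry of $\fcg$ with the previous subsection.

\begin{theorem}\label{thm:short-words}
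There is a constant $C_0$ with the following property.
If $g\in G$ has translation length zero on $\fcg$, then
\[ cgc^{-1}\in\WW\big(C_0,\;C_0(\|g\|+1)\big)\qquad\text{for some }c\in G. \]
\end{theorem}

\begin{proof}
Put $D=\|g\|+1$, and let $\lambda$ be a horizontal linear curve.
Choose a polygonal curve $\lambda'$ of size at most $D+1$ that is disjoint from $g\lambda$ and transverse to $\lambda$.
By Theorem~\ref{thm:hyperbolic}, some bicorn $\alpha$ of $\lambda$ and $\lambda'$ is within distance $C$ of the midpoint of a geodesic from $\lambda$ to $\lambda'$.
Lemma~\ref{lem:midpoint} and \eqref{eq:bicorn-size} give
\[ d^\dagger(\alpha,g\alpha)\le C,\qquad\size(\alpha)\le CD,\qquad\size(g\alpha)\le CD. \]

Let $\beta$ be a polygonal curve of size at most $CD$ that is disjoint from $g\alpha$ and transverse to $\alpha$.
There is a generic path of length at most $C$ from $\alpha$ to $\beta$.
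Applying Proposition~\ref{prop:small-paths} and appending $g\alpha$, we obtain a path
\[ \alpha=\gamma_0,\gamma_1,\dots,\gamma_r=g\alpha \]
with $r\le C$ and $\size(\gamma_i)\le CD$ for all $i$.

For $1\le i\le r$, Lemma~\ref{lem:straighten} gives $c_i\in G$ with $\|c_i\|\le CD$ such that $c_i(\gamma_{i-1})$ and $c_i(\gamma_i)$ are linear.
Put $c=c_1$ and $c_{r+1}=cg^{-1}$.
Then $\|c_{r+1}\|\le CD$, and $c_{r+1}(\gamma_r)=c(\alpha)$ is linear as well.
We have
\[ cgc^{-1}=(c_1c_2^{-1})(c_2c_3^{-1})\cdots(c_rc_{r+1}^{-1}). \]
The $i$-th factor has spread at most $CD$ and maps the linear curve $c_{i+1}(\gamma_i)$ to the linear curve $c_i(\gamma_i)$.
By Corollary~\ref{cor:linear}, it lies in $\WW(C,CD)$.
As $r\le C$, this proves the theorem.
\end{proof}

\subsection{Applications}
The conjugating map in Theorem~\ref{thm:short-words} may be expensive to write down.
As in \cite{Militon18}, this is harmless, because stable length is invariant under conjugation.

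\begin{proposition}\label{prop:criterion}
Let $\Lambda$ be either the trivial group or $\SL_2(\ZZ)$, acting linearly on $\TT$.
If $f\in G$ satisfies $\inf_{A\in\Lambda}\sigma(AfA^{-1})=0$, then $f$ is distorted in the group generated by $G$ and $\Lambda$.
\end{proposition}

\begin{proof}
Translation length on $\fcg$ is invariant under conjugation in $\Homeo(\TT)$.
By Corollary~\ref{cor:translation-length}, it therefore vanishes for $f$, and for all conjugates of powers of $f$.

For each $j\ge1$, choose $A_j\in\Lambda$ and $n_j\ge1$ such that $g_j=A_jf^{n_j}A_j^{-1}$ satisfies $\|g_j\|+1\le n_j/j^2$.
By Theorem~\ref{thm:short-words}, there are $c_j\in G$ and a set $X_j\subset V$ with at most $C_0$ elements, such that $c_jg_jc_j^{-1}$ is a word of length at most $C_0n_j/j^2$ in the elements of $X_j$ and their inverses.

We form a sequence $(h_i)$ in $V$ as follows.
At the even places, we list the elements of $X_1,X_2,\dots$ in this order.
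At the odd places, we list countably many elements of $V$ that generate a group containing $f$ and all $c_j$.
Let $\Gamma$ be generated by the finite set from Lemma~\ref{lem:storage} together with a finite generating set of $\Lambda$.
The elements of $X_j$ occur among the first $2C_0j$ terms of the sequence, so their word length in $\Gamma$ is at most $Cj$.
Hence
\[ |c_jg_jc_j^{-1}|\le Cj\cdot\frac{C_0n_j}{j^2}. \]
The element on the left is conjugate to $f^{n_j}$ in $\Gamma$.
So the stable length of $f$ in $\Gamma$ is at most $CC_0/j$ for every $j$, and must be zero.
\end{proof}

\begin{remark}\label{rem:higher-genus}
Theorem~\ref{thm:hyperbolic} has an analogue in every genus.
What is special to the torus is that the complement of a curve is an annulus, which contains arbitrarily many disjoint parallel copies of itself.
Proposition~\ref{prop:annulus} relies on this, and we have no substitute for it in genus at least two.
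\end{remark}

It remains to deduce the theorems from the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Let $f$ lie in the subgroup of $G$ generated by a finite set $X$.
Then $\|f^n\|\le|f^n|\cdot\max_{h\in X}\|h\|$.
So if $f$ is distorted in $G$, then $\sigma(f)=0$, and $f$ is a pseudo-rotation.
The converse is Proposition~\ref{prop:criterion} with $\Lambda$ trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full-group}]
By Theorem~\ref{thm:intro}, the map $f$ is not distorted in $G$.
Let $u$ be the difference of the endpoints of its rotation set, so that $\sigma(AfA^{-1})=|Au|$ for $A\in\SL_2(\ZZ)$.
As $u$ has irrational slope, the Euclidean algorithm applied to its two coordinates produces matrices $A\in\SL_2(\ZZ)$ with $|Au|$ arbitrarily small.
Proposition~\ref{prop:criterion} now shows that $f$ is distorted in $\Homeo(\TT)$.
\end{proof}

\begin{thebibliography}{BHMMW22}

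\bibitem[Avi08]{Avila}
A.~Avila.
\newblock Distortion elements in $\mathrm{Diff}^\infty(\mathbb R/\mathbb Z)$.
\newblock arXiv:0808.2334, 2008.

\bibitem[BCLP04]{BCLP}
F.~B\'eguin, S.~Crovisier, F.~Le~Roux and A.~Patou.
\newblock Pseudo-rotations of the closed annulus: variation on a theorem of J.~Kwapisz.
\newblock {\em Nonlinearity}, 17:1427--1453, 2004.

\bibitem[B\"ok26]{Boeke}
L.~B\"oke.
\newblock Non-orientable surfaces have stably unbounded homeomorphism group.
\newblock arXiv:2602.10707, 2026.

\bibitem[BHMMW22]{BHMMW}
J.~Bowden, S.~Hensel, K.~Mann, E.~Militon and R.~Webb.
\newblock Rotation sets and actions on curves.
\newblock {\em Adv. Math.}, 408:108579, 2022.

\bibitem[BHW22]{BHW1}
J.~Bowden, S.~Hensel and R.~Webb.
\newblock Quasi-morphisms on surface diffeomorphism groups.
\newblock {\em J. Amer. Math. Soc.}, 35:211--231, 2022.

\bibitem[BHW24]{BHW2}
J.~Bowden, S.~Hensel and R.~Webb.
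\newblock Towards the boundary of the fine curve graph.
\newblock arXiv:2402.18948, 2024.

\bibitem[BIP08]{BIP}
D.~Burago, S.~Ivanov and L.~Polterovich.
\newblock Conjugation-invariant norms on groups of geometric origin.
\newblock In {\em Groups of diffeomorphisms}, Adv. Stud. Pure Math. 52, pages 221--250, 2008.

\bibitem[CF06]{CF}
D.~Calegari and M.~Freedman.
\newblock Distortion in transformation groups. With an appendix by Y.~de Cornulier.
\newblock {\em Geom. Topol.}, 10:267--293, 2006.

\bibitem[CDP90]{CDP}
M.~Coornaert, T.~Delzant and A.~Papadopoulos.
\newblock {\em G\'eom\'etrie et th\'eorie des groupes}.
\newblock Lecture Notes in Mathematics 1441, Springer, 1990.

\bibitem[EK71]{EK}
R.~Edwards and R.~Kirby.
\newblock Deformations of spaces of imbeddings.
\newblock {\em Ann. of Math.}, 93:63--88, 1971.

\bibitem[FH06]{FH}
J.~Franks and M.~Handel.
\newblock Distortion elements in group actions on surfaces.
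\newblock {\em Duke Math. J.}, 131:441--468, 2006.

\bibitem[Kwa03]{Kwapisz}
J.~Kwapisz.
\newblock Combinatorics of torus diffeomorphisms.
\newblock {\em Ergodic Theory Dynam. Systems}, 23:559--586, 2003.

\bibitem[Man16]{Mann}
K.~Mann.
\newblock Automatic continuity for homeomorphism groups and applications.
\newblock {\em Geom. Topol.}, 20:3033--3056, 2016.

\bibitem[MM00]{MM}
H.~Masur and Y.~Minsky.
\newblock Geometry of the complex of curves II: hierarchical structure.
\newblock {\em Geom. Funct. Anal.}, 10:902--974, 2000.

\bibitem[Mil14]{Militon14}
E.~Militon.
\newblock Distortion elements for surface homeomorphisms.
\newblock {\em Geom. Topol.}, 18:521--614, 2014.

\bibitem[Mil18]{Militon18}
E.~Militon.
\newblock Conjugacy class of homeomorphisms and distortion elements in groups of homeomorphisms.
\newblock {\em J. \'Ec. polytech. Math.}, 5:565--604, 2018.

\bibitem[MZ89]{MZ}
M.~Misiurewicz and K.~Ziemian.
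\newblock Rotation sets for maps of tori.
\newblock {\em J. London Math. Soc.}, 40:490--506, 1989.

\bibitem[Pol02]{Polterovich}
L.~Polterovich.
\newblock Growth of maps, distortion in groups and symplectic geometry.
\newblock {\em Invent. Math.}, 150:655--686, 2002.

\bibitem[Ras20]{Rasmussen}
A.~Rasmussen.
\newblock Uniform hyperbolicity of the graphs of nonseparating curves via bicorn curves.
\newblock {\em Proc. Amer. Math. Soc.}, 148:2345--2357, 2020.

\end{thebibliography}

\end{document}
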